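\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Lieb-Thirring and P\'olya conjectures under symmetry]{The Lieb-Thirring and P\'olya conjectures under rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lieb-Thirring conjecture for all potentials invariant under rotations of five coordinates, in particular for all radial potentials in dimension at least five. We prove P\'olya's conjecture for all domains invariant under rotations of nine coordinates, in particular for all solids of revolution in dimension at least ten. The main tool is Yang's inequality for a problem whose spectral parameter is the angular momentum. The same change of parameter gives the Berezin-Li-Yau inequality in hyperbolic space conjectured by Laptev.
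\end{abstract}
\maketitle

\section{Introduction}

Bounds for the eigenvalues of Schr\"odinger operators by volumes in phase space are a classical subject, see \cite{FLW23}. Write $t_\pm=\max\{\pm t,0\}$ and
$$L_{\gamma,d}:=\frac1{(2\pi)^{d}}\int_{\R^d}(1-|\xi|^2)_+^\gamma\,d\xi=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\Gamma(\gamma+1+\frac d2)}.$$
In 1976, Lieb and Thirring \cite{LT76} conjectured that for $d\geq3$ and $V\geq0$,
\begin{equation}\label{eq:LT}\tag{Lieb-Thirring}
\Tr(-\Delta-V)_-\leq L_{1,d}\int_{\R^d}V^{1+\frac d2}.
\end{equation}
By Weyl's law the constant cannot be lowered. The analogous bound for $\Tr(-\Delta-V)_-^\gamma$ was proved for $\gamma\geq\frac32$ by Laptev and Weidl \cite{LW00}, and it fails for $\gamma<1$ by an example of Helffer and Robert \cite{HR90}. For $\gamma=1$ it is known up to a factor, e.g. $\pi/\sqrt3$ in \cite{DLL08} and $1.456$ in \cite{FHJN21}. These bounds are lifted from dimension one, where a factor of at least $2/\sqrt3$ is unavoidable.

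For the Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of an open set $\Omega\subset\R^d$ of finite measure, P\'olya \cite{Pol61} conjectured that
\begin{equation}\label{eq:Polya}\tag{P\'olya}
\sharp\{j:\lambda_j<\Lambda\}\leq L_{0,d}\,|\Omega|\,\Lambda^{\frac d2},\qquad \Lambda>0,
\end{equation}
and proved it for tiling domains. Berezin \cite{Ber72} and Li and Yau \cite{LY83} obtained its integrated form. Later \eqref{eq:Polya} was established for certain products by Laptev \cite{Lap97} and by He and Wang \cite{HW24}, and for balls and planar annuli by Filonov, Levitin, Polterovich and Sher \cite{FLPS23,FLPS25}.

Another line of work began with Payne, P\'olya and Weinberger \cite{PPW56}, who used products of coordinate functions and eigenfunctions as trial functions. It led to Yang's inequality \cite{Yang91,HS97} and to the recursion of Cheng and Yang \cite{CY07}. Hua, Lin and Su \cite{HLS17} carried this scheme to the integer lattice, keeping exact track of the extra term which appears once the operator is no longer the flat Laplacian. Stubbe \cite{Stu10} observed that Yang's inequality gives sharp Lieb-Thirring bounds for moments of order $\gamma\geq2$. The two conjectures concern the orders $1$ and $0$, which the method does not reach directly.

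In this paper we apply Yang's inequality after a change of spectral parameter which raises the order. For a Lieb-Thirring problem it is a term arising from a change of variables that decides the inequality. We call a function or a set in $\R^d=\R^m\times\R^{d-m}$ \emph{$SO(m)$-invariant} if it is invariant under rotations of the first factor.

\begin{thm}[Lieb-Thirring inequality]\label{thm:LT}
Let $d\geq5$ and let $0\leq V\in L^{1+d/2}(\R^d)$ be $SO(5)$-invariant. Then \eqref{eq:LT} holds. In particular, it holds for every radial potential in dimension $d\geq5$.
\end{thm}

To our knowledge, the sharp constant for radial potentials was not known for any $\gamma\in[1,\frac32)$ in any dimension $d\geq3$. Theorem~\ref{thm:LT} has the following consequences, which are proved in Section~\ref{s:app}.

\begin{coro}\label{coro:kin}
Let $d\geq5$. For $\gamma\geq1$ and $SO(5)$-invariant $0\leq V\in L^{\gamma+d/2}(\R^d)$,
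$$\Tr(-\Delta-V)_-^\gamma\leq L_{\gamma,d}\int_{\R^d} V^{\gamma+\frac d2}.$$
If $u_1,\dots,u_N\in H^1(\R^d)$ are orthonormal in $L^2$ and $\rho=\sum_i|u_i|^2$ is $SO(5)$-invariant, then
$$\sum_{i=1}^N\int_{\R^d}|\nabla u_i|^2\geq\frac d{d+2}\,L_{0,d}^{-\frac2d}\int_{\R^d}\rho^{1+\frac2d}.$$
\end{coro}

With more symmetry we reach the counting function.

\begin{thm}[P\'olya inequality]\label{thm:Polya}
Let $d\geq9$ and let $\Omega\subset\R^d$ be an $SO(9)$-invariant open set of finite measure. Then \eqref{eq:Polya} holds. In particular, it holds for every solid of revolution about a line in dimension $d\geq10$.
\end{thm}

No regularity, convexity or thinness of $\Omega$ is assumed. We do not prove either conjecture without symmetry, and radial potentials in dimensions $3$ and $4$ are not covered.

Both theorems rest on the next estimate. Let $D$ be a bounded open set whose closure lies in the half-space $\{(r,z):r>0,\ z\in\R^n\}$, $n\geq0$. We denote by $\tau_j(V,W)$ the positive eigenvalues, with multiplicity, of
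\begin{equation}\label{eq:pencil}
\Delta v+Vv=\tau Wv,\qquad v\in H_0^1(D).
\end{equation}

\begin{thm}[Weighted moment inequality]\label{thm:moment}
Let $V$ be continuous on $\overline D$, let $W=W(r)$ be smooth and positive on $(0,\infty)$, and set
$$q:=\tfrac14(\log W)''-\tfrac1{16}\big((\log W)'\big)^2.$$
Then for any $\gamma\geq2$,
$$\sum_j\tau_j(V,W)^\gamma\leq L_{\gamma,n+1}\int_DW^{-\gamma}(V-q)_+^{\gamma+\frac{n+1}2}\,dr\,dz.$$
\end{thm}

We derive it from Yang's inequality for the coordinate $g=\int\sqrt W\,dr$ and from Stubbe's monotonicity argument. It could also be deduced from the operator-valued inequality of \cite{LW00}.

The use of angular momentum as a spectral parameter, the case $W=r^{-2}$, is due to Glaser, Grosse and Martin \cite{GGM78}, who counted bound states of radial potentials in this way. Theorem~\ref{thm:LT} needs the whole family $W=r^{-2}+\theta$, $\theta>0$. Averaged over $\theta$, the term $q$ compensates for the discreteness of the spectrum of $S^4$. For Theorem~\ref{thm:Polya} the compensation comes from the Dirichlet condition.

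The change of parameter also applies in the hyperbolic space $\mathbb H^d$ of curvature $-1$.

\begin{thm}[Berezin-Li-Yau inequality]\label{thm:hyp}
Let $d\geq2$ and let $\lambda_j$ be the Dirichlet eigenvalues of an open set $\Omega\subset\mathbb H^d$ of finite volume. Then for any $\Lambda>0$,
$$\sum_j\Big(\Lambda+\frac{(d-1)^2}4-\lambda_j\Big)_+\leq L_{1,d}\,\mathrm{vol}(\Omega)\,\Lambda^{1+\frac d2}.$$
\end{thm}

Dai and Zhao \cite{DZ26} record this shifted inequality as a conjecture made by Laptev in 2023. They prove it for geodesic balls and give a weaker bound for general sets; see also \cite{ILW24}. Our proof uses a trace inequality in place of Yang's inequality.

Section~\ref{s:pre} contains the change of parameter and some elementary estimates. Theorems~\ref{thm:moment}, \ref{thm:LT} and \ref{thm:Polya} are proved in Section~\ref{s:proof}. Corollary~\ref{coro:kin} and Theorem~\ref{thm:hyp} are treated in Section~\ref{s:app}.

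\section{Preliminaries}\label{s:pre}

We put $L_{\gamma,0}=1$ and use the identities
\begin{equation}\label{eq:const}
L_{\gamma,d}L_{\gamma+\frac d2,d'}=L_{\gamma,d+d'},\qquad L_{\gamma-1,d}=\frac{\gamma+\frac d2}{\gamma}L_{\gamma,d},\qquad |S^k|L_{0,k}=\frac2{k!}.
\end{equation}
The numbers $\tau_j(V,W)$ are defined by \eqref{eq:pencil} on any bounded open set $D$, provided that $V$ is bounded and $W$ lies between two positive constants. Let $N(\cdot)$ count the negative eigenvalues of an operator with Dirichlet condition on $D$. By the min-max principle,
\begin{equation}\label{eq:count}
N(-\Delta-V+sW)=\sharp\{j:\tau_j(V,W)>s\},\qquad s\geq0.
\end{equation}
The following identity raises the order of the moments.

\begin{lemma}\label{lem:ray}
For two weights $W_0,W_1$ as above and $a>0$,
$$\int_0^\infty\!\!\int_0^\infty s^{a-1}N(-\Delta-V+sW_0+EW_1)\,dE\,ds=\frac1{a+1}\int_0^\infty\sum_j\tau_j(V,W_0+\theta W_1)^{a+1}\,d\theta.$$
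\end{lemma}
\begin{proof}
Substitute $E=\theta s$, apply \eqref{eq:count} with $W=W_0+\theta W_1$, and integrate in $s$.
\end{proof}

For $D$ as in the introduction, let
$$\Omega_D:=\{(y,z)\in\R^{k+1}\times\R^n:(|y|,z)\in D\},\qquad r=|y|.$$
Let $V=V(r,z)$. Write functions on $\Omega_D$ as sums of terms $r^{-k/2}v(r,z)Y(y/r)$, with $Y$ a spherical harmonic of degree $l$. Then the Dirichlet operator $-\Delta-V$ on $\Omega_D$ becomes the direct sum of $m_l$ copies of
\begin{equation}\label{eq:sector}
-\partial_r^2-\Delta_z-V+\frac{s_l}{r^2}\quad\text{on }D,\qquad s_l=\Big(l+\frac k2\Big)\Big(l+\frac k2-1\Big),\quad l\geq0.
\end{equation}
The multiplicities satisfy
\begin{equation}\label{eq:mult}
\sum_{l\leq L}m_l=\frac{(2L+k)(L+k-1)!}{k!\,L!}.
\end{equation}
We need two bounds for these numbers. Estimates of a similar kind are studied in \cite{BLPS23}.

\begin{lemma}\label{lem:sphere}
For any $s\geq0$,
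\begin{align}
36\sum_lm_l(s-s_l)_+&\leq s^3+\frac98s^2&&\text{if }k=4,\label{eq:S4}\\
\frac{8!}2\sum_{l:\,s_l<s}m_l&\leq s^4+4\Big(s-\frac92\Big)_+^{7/2}&&\text{if }k=8.\label{eq:S8}
\end{align}
\end{lemma}
\begin{proof}
We may assume $s>s_0$. Let $L$ be the largest index with $s_L<s$, and set $\mu=L+\frac k2$.

For $k=4$, \eqref{eq:mult} and induction on $L$ give
$$\sum_{l\leq L}m_l=\frac{\mu^2(\mu^2-1)}{12},\qquad\sum_{l\leq L}m_ls_l=\frac{\mu^2(\mu^2-1)^2}{18}.$$
With $p=\mu^2-1\geq3$, the left side of \eqref{eq:S4} equals $(p^2+p)(3s-2p)$, and
$$s^3+s^2-(p^2+p)(3s-2p)=(s-p)^2(s+2p)+(s-p)(s-2p).$$
This is nonnegative for $s\leq p$. For $s=p+\delta$ with $\delta>0$, it is at least $3p\delta^2-p\delta\geq-\frac p{12}\geq-\frac{s^2}8$.

For $k=8$ it suffices to bound the left side of \eqref{eq:S8} by the right side taken at $t=s_L=\mu(\mu-1)\geq12$. The left side equals
$$\mu^2(\mu^2-1)(\mu^2-4)(\mu^2-9)=\Big(t+2+4\sqrt{t+\tfrac14}\Big)\,t(t-2)(t-6).$$
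We have $(t+2)t(t-2)(t-6)\leq t^4-6t^3$. The inequality of arithmetic and geometric means for seven numbers, followed by convexity, gives
$$4\sqrt{t+\tfrac14}\;t(t-2)(t-6)\leq4\big(t-\tfrac94\big)^{7/2}\leq4\big(t-\tfrac92\big)^{7/2}+\tfrac{63}2\big(t-\tfrac94\big)^{5/2}.$$
The maximum of $t^{-3}(t-\frac94)^{5/2}$ is $5^{5/2}/324<0.173$, attained at $t=\frac{27}2$. So the last term is less than $6t^3$.
\end{proof}

The Araki-Lieb-Thirring inequality \cite{Ara90} states that
$$\Tr(BAB)^{\alpha\alpha'}\leq\Tr(B^\alpha A^\alpha B^\alpha)^{\alpha'},\qquad\alpha\geq1,\ \alpha'>0,$$
for bounded nonnegative operators $A,B$. It has the following consequences for constant potentials.

\begin{prop}\label{prop:ALT}
Let $D\subset\R^\ell$ be bounded and open. For a constant $\Lambda>0$ and $\gamma\geq1$,
\begin{equation}\label{eq:KSS}
\sum_j\tau_j(\Lambda,W)^\gamma\leq L_{\gamma,\ell}\,\Lambda^{\gamma+\frac\ell2}\int_DW^{-\gamma}.
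\end{equation}
Moreover, with $K(X):=(2\pi)^{-\ell}\int_{\R^\ell}(1-|\xi|^2)_+^2e^{i\xi\cdot X}d\xi$,
\begin{equation}\label{eq:HS}
\sum_j\tau_j(1,W)^4\leq\int_D\int_D\frac{K(X-X')^2}{W(X)^2W(X')^2}\,dX\,dX'.
\end{equation}
\end{prop}
\begin{proof}
On $L^2(\R^\ell)$ let $A=(\Lambda+\Delta)_+$, and let $B$ be multiplication by $W^{-1/2}1_D$. For $v\in H_0^1(D)$ and $\psi=W^{1/2}v$, we have $\int(\Lambda v^2-|\nabla v|^2)\leq\langle\psi,BAB\psi\rangle$ and $\int Wv^2=\|\psi\|^2$. Hence $\tau_j$ is at most the $j$-th eigenvalue of $BAB$. Take $(\alpha,\alpha')=(\gamma,1)$ for \eqref{eq:KSS} and $(\alpha,\alpha')=(2,2)$ for \eqref{eq:HS}.
\end{proof}

We end this section with two inequalities for functions of one variable.

\begin{lemma}\label{lem:w}
Let $w(x):=\frac14x(6-5x)$. For any $U\geq0$ and $\alpha>1$,
$$\int_0^1\Big[2x\,(U-w(x))_+^\alpha+\frac{3\alpha}8(U-w(x))_+^{\alpha-1}\Big]dx\leq U^\alpha.$$
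\end{lemma}
\begin{proof}
We claim that for all $U\geq0$,
\begin{equation}\label{eq:w1}
\frac38\,\big|\{x\in[0,1]:w(x)<U\}\big|\leq\int_0^12x\min\{U,w(x)\}\,dx.
\end{equation}
Note that $w=\frac9{20}-\frac54(x-\frac35)^2$ and $\int_0^12xw\,dx=\frac38$. So \eqref{eq:w1} is an equality for $U\geq\frac9{20}$.

For $\frac14\leq U\leq\frac9{20}$, write $U=\frac9{20}-\frac54\epsilon^2$ with $0\leq\epsilon\leq\frac25$. Then \eqref{eq:w1} reads $\frac38(1-2\epsilon)\leq\frac38-2\epsilon^3$, which is true.

For $U\leq\frac14$, the set on the left is $[0,x_0)$, where $x_0\leq\frac15$ and $U=w(x_0)\geq\frac54x_0$. The left side is then at most $\frac3{10}U$, and the right side is at least $(1-x_0^2)U\geq\frac{24}{25}U$. This proves the claim.

By \eqref{eq:w1}, $\int_0^1[2x(t-w)_++\frac381_{\{w<t\}}]\,dx\leq t$ for all $t\geq0$. Multiply by $\alpha(\alpha-1)(U-t)^{\alpha-2}$ and integrate over $t\in(0,U)$, using $w\geq0$ on $[0,1]$.
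\end{proof}

\begin{lemma}\label{lem:K}
Let $K_1(h):=\frac1{2\pi}\int_{-1}^1(1-\xi^2)^2e^{i\xi h}d\xi$. For any $R>0$,
$$\int_\R K_1(h)^2\Big(1-\frac{|h|}R\Big)_+^4dh+\frac{4L_{7/2,1}}R\Big(1-\frac{19}{4R^2}\Big)_+^4\leq L_{4,1}.$$
\end{lemma}
\begin{proof}
By Plancherel's theorem, $\int K_1^2=L_{4,1}=\frac{128}{315\pi}$ and $\int h^2K_1^2=3L_{4,1}$. In terms of spherical Bessel functions, $K_1=\frac8\pi h^{-2}j_2(h)$. Their recurrence relations give $\big(h^{-2}(j_1^2+j_2^2)\big)'=-8h^{-3}j_2^2$, and $j_1(h)/h\to\frac13$ as $h\to0$. Hence $\int_0^\infty h^{-3}j_2^2\,dh=\frac1{72}$ and $\int|h|K_1^2=\frac{35}{8\pi}L_{4,1}$.

Since $1-(1-x)_+^4\geq4x-6x^2$ for $x\geq0$, we obtain
$$\Phi(R):=1-\frac1{L_{4,1}}\int_\R K_1^2\Big(1-\frac{|h|}R\Big)_+^4dh\geq\frac{5.57}R-\frac{18}{R^2}.$$
As $4L_{7/2,1}/L_{4,1}=11025\pi/8192<4.23$, it is enough to show
$$\Phi(R)\geq\Psi(R):=\frac{4.23}R\Big(1-\frac{19}{4R^2}\Big)_+^4.$$
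The function $\Phi$ is nonincreasing, so $\Phi(R)\geq\Phi(6)>0.42$ for $R\leq6$. The maximum of $\Psi$, attained at $R^2=\frac{171}4$, is less than $0.41$.

For $R\geq6$ we have $x:=\frac{19}{4R^2}\leq0.132$, so that $(1-x)^4\leq1-3.2x$. Therefore
$$R\big(\Phi(R)-\Psi(R)\big)\geq1.34-\frac{18}R+\frac{64}{R^2}>0,$$
because $18^2<4\cdot1.34\cdot64$.
\end{proof}

\section{Proof of main results}\label{s:proof}

We begin with a model operator, for which we follow the arguments of \cite{Yang91,HS97,HLS17,Stu10}. Let $J$ be a bounded interval with coordinate $g$, and let $Z\subset\R^n$ be a bounded box. Let $\phi>0$ be continuous on $\overline J$ and let $Q$ be continuous on $\overline{J\times Z}$. For $\beta>0$ consider
$$H_\beta:=-\beta\,\partial_g^2-\phi(g)\Delta_z-Q$$
on $J\times Z$ with Dirichlet condition, defined by its quadratic form. Let $u_i$ be a real orthonormal basis of eigenfunctions, with eigenvalues $\lambda_i$, and set $T_i:=\beta\int|\partial_gu_i|^2$.

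\begin{prop}[Yang type inequality]\label{prop:Yang}
We have
$$\sum_{\lambda_i<0}\lambda_i^2\leq4\sum_{\lambda_i<0}|\lambda_i|\,T_i.$$
\end{prop}
\begin{proof}
Set $a_{ij}:=\int gu_iu_j$ and $b_{ij}:=\int u_j\,\partial_gu_i$. Test the equation for $u_j$ with $gu_i$, test the equation for $u_i$ with $gu_j$, and subtract. This gives
$$(\lambda_j-\lambda_i)a_{ij}=-2\beta b_{ij}.$$
By Parseval's identity, $\sum_ja_{ij}b_{ij}=\int gu_i\partial_gu_i=-\frac12$ and $\sum_jb_{ij}^2=T_i/\beta$. Thus
$$\sum_j(\lambda_j-\lambda_i)a_{ij}^2=\beta,\qquad\sum_j(\lambda_j-\lambda_i)^2a_{ij}^2=4\beta T_i,$$
and so
$$\beta\sum_{\lambda_i<0}(\lambda_i^2+4\lambda_iT_i)=\sum_{\lambda_i<0}\sum_j\lambda_i\lambda_j(\lambda_j-\lambda_i)a_{ij}^2.$$
The terms with $\lambda_j<0$ cancel by antisymmetry, and the others are nonpositive.
\end{proof}

A recursion in $\beta$ turns this into a sharp bound.

\begin{prop}\label{prop:model}
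For any $\gamma\geq2$,
$$\Tr(H_1)_-^\gamma\leq L_{\gamma,n+1}\int_{J\times Z}\phi^{-\frac n2}\,Q_+^{\gamma+\frac{n+1}2}.$$
\end{prop}
\begin{proof}
We use induction on $n$. It suffices to treat $\gamma=2$: as in \cite{AL78}, the general case follows by replacing $Q$ with $Q-t$ and integrating against $t^{\gamma-3}dt$ over $(0,\infty)$.

Let $R(\beta):=\Tr(H_\beta)_-^2$ and $0<\epsilon<1$. The form of $H_{(1-\epsilon)\beta}$ takes the value $\lambda_i-\epsilon T_i$ at $u_i$. By Jensen's inequality and Proposition~\ref{prop:Yang},
$$R((1-\epsilon)\beta)\geq\sum_{\lambda_i<0}(|\lambda_i|+\epsilon T_i)^2\geq\Big(1+\frac\epsilon2\Big)R(\beta).$$
Fix $\beta<1$. Iterate this $M$ times with $1-\epsilon=\beta^{1/M}$, starting from the parameter $1$, and let $M\to\infty$. We get $R(1)\leq\sqrt\beta\,R(\beta)$.

Divide $J$ into finitely many intervals $I$, and set
$$\phi_I:=\min_{\overline I}\phi,\qquad Q_I(z):=\max_{\overline I}Q(\cdot,z),\qquad h_I:=-\phi_I\Delta_z-Q_I\ \text{ on }Z.$$
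By Neumann bracketing in $g$,
$$R(\beta)\leq\sum_I\sum_{e}\sum_{p=0}^\infty\Big(e+\frac{\beta\pi^2p^2}{|I|^2}\Big)_-^2,$$
where $e$ runs over the finitely many negative eigenvalues of $h_I$. Letting $\beta\to0$ in these Riemann sums yields
$$R(1)\leq L_{2,1}\sum_I|I|\,\Tr(h_I)_-^{5/2}\leq L_{2,1}L_{5/2,n}\sum_I|I|\,\phi_I^{-\frac n2}\int_Z(Q_I)_+^{\frac{5+n}2}.$$
The last step is trivial for $n=0$. For $n\geq1$ it is the induction hypothesis applied to $h_I/\phi_I$. Refining the partition and using \eqref{eq:const} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Suppose first that $D$ is a box. Introduce the coordinate $g$ by $dg=\sqrt W\,dr$, and write $v=W^{-1/4}u$. Since $(W^{-1/4})''=-qW^{-1/4}$, integration by parts gives
$$\int Wv^2\,dr=\int u^2\,dg,\qquad\int|\partial_rv|^2\,dr=\int|\partial_gu|^2\,dg+\int qv^2\,dr.$$
Hence the numbers $-\tau_j(V,W)$ are the negative eigenvalues of $H_1$ with $\phi=1/W$ and $Q=(V-q)/W$. Proposition~\ref{prop:model} gives the assertion.

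In general, enclose $D$ in a box whose closure lies in the half-space. Given an open set $D'\Subset D$, choose $\chi\in C_c(D)$ with $0\leq\chi\leq1$ and $\chi=1$ on $D'$. The eigenvalues $\tau_j$ for $V$ on $D'$ are at most those for $q+\chi(V-q)$ on the box. Apply the first case and let $D'$ exhaust $D$.
\end{proof}

We next treat the Lieb-Thirring inequality.

\begin{proof}[Proof of Theorem~\ref{thm:LT}]
Here $k=4$ and $n=d-5$. The left side of \eqref{eq:LT} is the supremum of
$$\sum_i\int\big(V|u_i|^2-|\nabla u_i|^2\big)$$
over finite orthonormal systems. As $\{y=0\}$ has zero capacity, we may take $u_i\in C_c^\infty(\{y\neq0\})$. For a fixed system this sum is continuous in $V\in L^{1+d/2}$. So we may assume that $V$ is continuous, and replace $\R^d$ by some $\Omega_D$ with Dirichlet condition.

By \eqref{eq:sector}, we have to bound $\sum_lm_lF(s_l)$, where, on $D$,
$$F(s):=\Tr\Big(-\Delta-V+\frac s{r^2}\Big)_-=\int_0^\infty N\Big(-\Delta-V+\frac s{r^2}+E\Big)\,dE.$$
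As a supremum of affine functions, $F$ is convex. It vanishes for large $s$. Hence $F(s)=\int(t-s)_+\,d\nu(t)$ for $s>0$, with a positive measure $\nu$ on $(0,\infty)$. By \eqref{eq:S4} and Lemma~\ref{lem:ray} with $a=2$ and $a=1$,
\begin{align}
36\sum_lm_lF(s_l)&\leq\int\Big(t^3+\frac98t^2\Big)d\nu(t)=\int_0^\infty\Big(6s+\frac94\Big)F(s)\,ds\nonumber\\
&=\int_0^\infty\sum_j\Big(2\,\tau_j(V,W_\theta)^3+\frac98\,\tau_j(V,W_\theta)^2\Big)d\theta,\label{eq:rays}
\end{align}
where $W_\theta:=r^{-2}+\theta$.

Put $x:=(1+\theta r^2)^{-1}$. Then
$$W_\theta=\frac1{r^2x},\qquad(\log W_\theta)'=-\frac{2x}r,\qquad(\log W_\theta)''=\frac{6x-4x^2}{r^2}.$$
So $q=w(x)/r^2$, with $w$ as in Lemma~\ref{lem:w}. For fixed $r$, the variable $x$ runs over $(0,1)$ and $|d\theta|=r^{-2}x^{-2}\,dx$.

Set $U:=r^2V$ and $\alpha:=3+\frac{n+1}2=1+\frac d2$. Theorem~\ref{thm:moment} with $\gamma=3$ and $\gamma=2$ gives
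\begin{align*}
\int_0^\infty\sum_j\tau_j(V,W_\theta)^3\,d\theta&\leq L_{3,n+1}\int_Dr^{4-2\alpha}\int_0^1x\,(U-w)_+^\alpha\,dx\,dr\,dz,\\
\int_0^\infty\sum_j\tau_j(V,W_\theta)^2\,d\theta&\leq L_{2,n+1}\int_Dr^{4-2\alpha}\int_0^1(U-w)_+^{\alpha-1}\,dx\,dr\,dz.
\end{align*}
By \eqref{eq:const}, $L_{2,n+1}=\frac\alpha3L_{3,n+1}$ and $\frac1{36}=|S^4|L_{1,4}$. Combining \eqref{eq:rays} with Lemma~\ref{lem:w}, we conclude that
$$\sum_lm_lF(s_l)\leq|S^4|\,L_{1,4}L_{3,n+1}\int_Dr^4V^\alpha\,dr\,dz=L_{1,d}\int_{\Omega_D}V^{1+\frac d2}.\qedhere$$
\end{proof}

For the counting function, the discreteness of the sphere's spectrum costs a term of first order, the last term in \eqref{eq:S8}. We estimate it by Theorem~\ref{thm:moment} and absorb it in a gain in the leading term.

\begin{proof}[Proof of Theorem~\ref{thm:Polya}]
Here $k=8$ and $n=d-9$. By scaling we take $\Lambda=1$. Since $C_c^\infty(\Omega\setminus\{y=0\})$ is dense in $H_0^1(\Omega)$, the min-max principle allows us to assume that $\Omega=\Omega_D$ with $D$ as in the introduction. Write $\tau_j=\tau_j(1,r^{-2})$. By \eqref{eq:sector}, \eqref{eq:count} and \eqref{eq:S8},
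\begin{equation}\label{eq:P1}
\frac{8!}2\,\sharp\{j:\lambda_j<1\}=\frac{8!}2\sum_j\sum_{l:\,s_l<\tau_j}m_l\leq\sum_j\tau_j^4+4\sum_j\Big(\tau_j-\frac92\Big)_+^{7/2}.
\end{equation}

Apply Theorem~\ref{thm:moment} with $V=1-\frac9{2r^2}$ and $W=r^{-2}$, for which $q=\frac1{4r^2}$. This gives
\begin{equation}\label{eq:P2}
\sum_j\Big(\tau_j-\frac92\Big)_+^{7/2}\leq L_{7/2,n+1}\int_Dr^7\Big(1-\frac{19}{4r^2}\Big)_+^{4+\frac n2}dr\,dz.
\end{equation}

For the leading term we use \eqref{eq:HS}. Let $f=r^41_D$. For any vector $(h,h')\in\R\times\R^n$,
$$\int f(X)\,f\big(X+(h,h')\big)\,dX\leq\int_Dr^4(r-|h|)_+^4\,dr\,dz.$$
Indeed, the left side is even in $(h,h')$, and for $h\leq0$ the second factor is at most $(r-|h|)_+^4$. For $\zeta\in\R^n$ with $|\zeta|<1$, put $c=(1-|\zeta|^2)^{1/2}$. By Plancherel's theorem in $h'$,
$$\int_{\R^n}K(h,h')^2\,dh'=\frac1{(2\pi)^n}\int_{|\zeta|<1}c^{10}K_1(ch)^2\,d\zeta.$$
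Hence
\begin{equation}\label{eq:P3}
\sum_j\tau_j^4\leq\int_D\frac{r^8}{(2\pi)^n}\int_{|\zeta|<1}c^9\int_\R K_1(h)^2\Big(1-\frac{|h|}{cr}\Big)_+^4dh\,d\zeta\,dr\,dz.
\end{equation}

Now take $R=cr$ in Lemma~\ref{lem:K}, multiply by $(2\pi)^{-n}c^9r^8$, and integrate over $|\zeta|<1$ and over $D$. The first term becomes the right side of \eqref{eq:P3}. Since $L_{7/2,1}L_{4,n}=L_{7/2,n+1}$, the second becomes four times the right side of \eqref{eq:P2}. Thus the right side of \eqref{eq:P1} is at most $L_{4,1}L_{9/2,n}\int_Dr^8\,dr\,dz$. By \eqref{eq:const},
$$\sharp\{j:\lambda_j<1\}\leq|S^8|\,L_{0,8}L_{4,n+1}\int_Dr^8\,dr\,dz=L_{0,d}\,|\Omega_D|.\qedhere$$
\end{proof}

\section{Applications}\label{s:app}

We first derive the higher moments and the kinetic energy inequality from Theorem~\ref{thm:LT}.

\begin{proof}[Proof of Corollary~\ref{coro:kin}]
For $\gamma>1$ and $t>0$, the potential $(V-t)_+$ is $SO(5)$-invariant and belongs to $L^{1+d/2}$. As in \cite{AL78},
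\begin{align*}
\Tr(-\Delta-V)_-^\gamma&\leq\gamma(\gamma-1)\int_0^\infty t^{\gamma-2}\,\Tr\big(-\Delta-(V-t)_+\big)_-\,dt\\
&\leq\gamma(\gamma-1)L_{1,d}\int_{\R^d}\int_0^\infty t^{\gamma-2}(V-t)_+^{1+\frac d2}\,dt=L_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}.
\end{align*}
For the second assertion take $V=(\rho/L_{0,d})^{2/d}$, which lies in $L^{1+d/2}$ by the Sobolev inequality. Then
$$\sum_i\int|\nabla u_i|^2\geq\int V\rho-L_{1,d}\int V^{1+\frac d2}=\frac d{d+2}\,L_{0,d}^{-\frac2d}\int\rho^{1+\frac2d}.\qedhere$$
\end{proof}

In hyperbolic space no symmetry of the domain is needed. Berezin's argument \cite{Ber72}, applied along horospheres, produces the two parameters of Lemma~\ref{lem:ray}.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let $a=\frac{d-1}2$. Write the metric as $dt^2+e^{-2t}|dx|^2$ on $\R\times\R^{d-1}$, with volume element $e^{-2at}dt\,dx$. Multiplication by $e^{-at}$ transforms $-\Delta_{\mathbb H^d}-a^2$ into $-\partial_t^2-e^{2t}\Delta_x$ on $L^2(dt\,dx)$. So it suffices to bound
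$$S:=\sum_i\int\big(\Lambda|u_i|^2-|\partial_tu_i|^2-e^{2t}|\nabla_xu_i|^2\big)\,dt\,dx$$
for a finite orthonormal system $u_i\in C_c^\infty(\Omega)$.

Choose a compact set $C\subset\Omega$ containing the supports, and a bounded open interval $I$ with $C\subset I\times\R^{d-1}$. For $\epsilon>0$ and $t\in I$, put
$$\sigma(t):=\epsilon+|\{x:(t,x)\in C\}|.$$
Fix $\xi\in\R^{d-1}$. Let $v_j\in H_0^1(I)$ be a real orthonormal basis of $L^2(I,\sigma^{-1}dt)$ with
$$v_j''+(\Lambda-|\xi|^2e^{2t})v_j=E_j(\xi)\,\sigma^{-1}v_j.$$
Expand the unitary Fourier transform of $u_i$ in $x$ as $\widehat u_i(\cdot,\xi)=\sum_jc_{ij}v_j$. Then $c_{ij}$ is the inner product of $u_i$ with $(2\pi)^{-a}\sigma^{-1}v_je^{i\xi\cdot x}1_C$. Bessel's inequality gives $\sum_i|c_{ij}|^2\leq(2\pi)^{-2a}$. Therefore
\begin{align*}
S&\leq(2\pi)^{-2a}\int_{\R^{d-1}}\sum_jE_j(\xi)_+\,d\xi\\
&=aL_{0,d-1}\int_0^\infty\!\!\int_0^\infty s^{a-1}N\Big(-\partial_t^2-\Lambda+se^{2t}+\frac E\sigma\Big)\,dE\,ds,
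\end{align*}
where we used \eqref{eq:count} and substituted $s=|\xi|^2$. By Lemma~\ref{lem:ray} and \eqref{eq:KSS} with $\ell=1$ and $\gamma=a+1$,
\begin{align*}
S&\leq\frac a{a+1}L_{0,d-1}L_{a+1,1}\,\Lambda^{1+\frac d2}\int_I\int_0^\infty\Big(e^{2t}+\frac\theta{\sigma}\Big)^{-a-1}d\theta\,dt\\
&=L_{1,d-1}L_{a+1,1}\,\Lambda^{1+\frac d2}\int_I\sigma\,e^{-2at}\,dt.
\end{align*}
As $\epsilon\to0$, the last integral tends to $\mathrm{vol}(C)\leq\mathrm{vol}(\Omega)$. Finally, $L_{1,d-1}L_{a+1,1}=L_{1,d}$ by \eqref{eq:const}.
\end{proof}

\end{document}
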